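# Improved Hardness of Node-Disjoint Paths in Grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Node-Disjoint Paths (NDP) is NP-hard to approximate to within a factor $N^{\Omega(1/\log\log N)}$, even on $N$-vertex grids. The best previous factor, due to Chuzhoy, Kim and Nimavat, was $N^{\Omega(1/(\log\log N)^2)}$, under the assumption that NP has no randomized subexponential-time algorithms. Under the deterministic version of that assumption we obtain the factor $N^{\Omega(1/\log\log\log N)}$. We also give two reductions with a polynomial gap $N^{\Omega(1)}$: one from the Projection Games Conjecture, and one from 3SAT that runs in time $2^{O(n/\log^C n)}$ for any prescribed constant $C$. All results extend to node-disjoint and edge-disjoint paths in walls.

## 1 Introduction

An instance of the Node-Disjoint Paths problem (NDP) is an undirected graph on $N$ vertices with a list of vertex pairs, called *demand pairs*. The task is to connect as many pairs as possible by paths that share no vertices. We write NDP-Grid for the case of a square grid. In the Edge-Disjoint Paths problem (EDP) the paths may share vertices but not edges.

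Robertson and Seymour [RS95] solved NDP efficiently for any fixed number of pairs. The best known approximation factors are $O(\sqrt N)$ for NDP [KS04] and EDP [CKS06], $\tilde O(N^{9/19})$ for NDP in planar graphs [CKL16], and $\tilde O(N^{1/4})$ for NDP-Grid [CK15].

The strongest hardness result we know of is that of Chuzhoy, Kim and Nimavat [CKN18]. It is the main theorem of the first part of Nimavat's thesis [Nim23], and it also covers NDP and EDP in walls. Its proof is a randomized Cook reduction with superpolynomial running time. The table lists the known bounds and ours.

| Hardness factor | Graphs | Assumption | Reference |
|---|---|---|---|
| some constant | grids | $\mathsf P\ne\mathsf{NP}$ | [CK15] |
| $\log^{1/2-\epsilon}N$ | general | $\mathsf{NP}\not\subseteq\mathsf{ZPTIME}(n^{\mathrm{polylog}\,n})$ | [ACG+10] |
| $2^{\Omega(\sqrt{\log N})}$ | planar | $\mathsf{NP}\not\subseteq\mathsf{DTIME}(n^{O(\log n)})$ | [CKN17] |
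| $2^{\log^{1-\epsilon}N}$ | grids | $\mathsf{NP}\not\subseteq\mathsf{RTIME}(n^{\mathrm{polylog}\,n})$ | [CKN18, Nim23] |
| $N^{\Omega(1/(\log\log N)^2)}$ | grids | $\mathsf{NP}\not\subseteq\mathsf{RTIME}(2^{n^\delta})$ for some $\delta$ | [CKN18, Nim23] |
| $N^{\Omega(1/\log\log N)}$ | grids | $\mathsf P\ne\mathsf{NP}$ | Theorem 1.1 |
| $N^{\Omega(1/\log\log\log N)}$ | grids | $\mathsf{NP}\not\subseteq\mathsf{DTIME}(2^{n^\delta})$ for some $\delta$ | Theorem 1.2 |
| $N^{\Omega(1)}$ | grids | see the statement | Theorem 1.3 |

### 1.1 Our Results and Informal Overview of Techniques

Our main result improves the factor and weakens the assumption at the same time.

**Theorem 1.1.** *For some constant $c>0$, it is NP-hard to approximate NDP-Grid to within a factor $N^{c/\log\log N}$.*

**Theorem 1.2.** *For some constant $c>0$, NDP-Grid has no polynomial-time $N^{c/\log\log\log N}$-approximation algorithm, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{n^\delta})$ for every $\delta>0$.*

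The natural goal is NP-hardness of a fixed polynomial factor. We do not prove this. We obtain a polynomial factor from each of two stronger starting points.

**Theorem 1.3.**

*(a) If the Projection Games Conjecture (stated in Section 7.1) holds, then for some $\epsilon>0$ it is NP-hard to approximate NDP-Grid to within a factor $N^\epsilon$.*

*(b) For every constant $C$ there is $\epsilon>0$ such that a polynomial-time $N^\epsilon$-approximation for NDP-Grid would solve 3SAT with $n$ clauses in time $2^{O(n/\log^Cn)}$.*

**Theorem 1.4.** *Theorems 1.1–1.3 also hold for NDP and for EDP on wall graphs.*

A recent preprint announces that the Exponential Time Hypothesis is false [OAI26]; see also [MIT26]. None of our theorems assumes that hypothesis. Part (b) yields hardness provided that, for some $C$, 3SAT cannot be solved in time $2^{O(n/\log^Cn)}$. A $2^{o(n)}$-time algorithm does not by itself contradict this, but we have not determined whether the algorithm of [OAI26] does.

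All our reductions are deterministic and many-one. They pass through two-prover games with several rounds.

**From games to grids.** We cluster the terminals at many scales, one for each round. In a routing, the clusters of each scale must fall into small connected groups. This follows from a crossing-number argument that we take from [CKN18], where it is used at one scale. An authentication tag attached to each answer then turns the groups into a strategy in which the provers use short lists of answers. The loss does not accumulate over the rounds.

**Hard games.** The provers take turns holding a low-degree polynomial, and each round reduces the degree to about its square root. The ingredients come from the PCP literature:

- two-query composition [MR10, DH13];
- square-root degree reduction [BS08];
- dividing out a claimed value [BGKS20];
- decoding one polynomial per query so that errors add up, as in the distributional soundness of [DHK15].

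A recursion of depth $\log\log n$ gives the same factor for the closest vector problem [DKRS03].

**A polynomial gap from 3SAT.** A polynomial gap requires a constant number of rounds. We let one prover commit to $m$ small polynomials by sending only their sorted list. The sorting permutation can carry about $m\log m$ bits, but it is never sent. An entropy argument forces the provers to act as if they had fixed it.

### 1.2 Organization

Section 2 contains preliminaries. Section 3 defines the games and states the reduction to NDP-Grid, whose proof is deferred to Section 5. Section 4 proves Theorems 1.1 and 1.2, Section 6 treats walls, and Section 7 proves Theorem 1.3.

## 2 Preliminaries

We write $[c]=\{1,\dots,c\}$. The *density* of a subset of a finite set is the fraction of the set that it occupies.

**Grids and walls.** The grid vertex in row $i$ and column $j$ is $(i,j)$. The corresponding *wall* keeps all horizontal edges, keeps the edge from $(i,j)$ to $(i+1,j)$ only when $i\equiv j\pmod 2$, and discards vertices of degree one.

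**Theorem 2.1 ([PSS96]).** *A graph with degrees $d_v$ that has a drawing with $\chi$ crossings can be split into two parts, each with at most two thirds of the vertices, by deleting $O\big(\sqrt{\chi+\sum_v d_v^2}\big)$ edges.*

**Polynomials.** Throughout, $F$ is a field of sufficiently large prime order $Q$, and degree means total degree. A nonzero polynomial of degree $d$ vanishes on a set of density at most $d/Q$. For $H\subseteq F$, let $Z_H(s)=\prod_{a\in H}(s-a)$.

**Fact 2.2 ([Alo99]).** *A polynomial $f$ vanishes on $H^k$ iff $f(u)=\sum_{\ell=1}^k Z_H(u^{(\ell)})g_\ell(u)$ for some polynomials $g_\ell$, where $u^{(\ell)}$ is the $\ell$th coordinate of $u$. One can take $\deg g_\ell\le\deg f$.*

**Theorem 2.3 (Low-degree test [AS03]; see also [HKSS24]).** *There is an absolute constant $C_0\ge1$ with the following property. Let $k\ge2$, $d\ge1$, $0<\delta\le1/2$ and $Q\ge(d/\delta)^{C_0}$. Suppose that $f:F^k\to F$ satisfies*
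$$\mathbf E_{\xi,\theta\in F^k}\ \max_{\deg p\le d}\ \Pr_{\lambda\in F}[f(\xi+\lambda\theta)=p(\lambda)]\ge\delta .$$
*Then $f$ agrees with some polynomial of degree at most $d$ on a set of density at least $\delta^{C_0}$.*

**Surfaces.** For a tuple $z=(z_1,\dots,z_c)$ of points or of field elements, let $I_z$ be the polynomial map of degree less than $c$ with $I_z(i)=z_i$. The *surface* through $z\in(F^k)^c$ with parameters $\xi,\theta\in F^k$ is
$$\Gamma(s,\lambda)=I_z(s)+Z_{[c]}(s)\,(\xi+\lambda\theta).$$
It satisfies $\Gamma(i,\lambda)=z_i$ for $i\in[c]$. A *position* is a pair $r=(s,\lambda)\in(F\setminus[c])\times F$. For fixed $z,\theta$ and a fixed position $r$, the map $\xi\mapsto\Gamma(r)$ is a bijection.

## 3 Two-Prover Games with Several Rounds

The provers are $A$ and $B$. If $P$ is one of them, $\bar P$ is the other. A *game with $R$ rounds* consists of:

- finite question sets $\mathcal X^P_j$ for $j\le R+1$, and answer sets $\mathcal A^P_j$ for $j\le R$;
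- finite sets $\mathcal W_j$ of public values for $j\le R+1$, where $\prod_j|\mathcal X^A_j|=\prod_j|\mathcal X^B_j|=\prod_j|\mathcal W_j|=:K$;
- an explicit list of *accepting transcripts*, each specifying all questions $x^P_j$ and all answers $a^P_j$.

The last question is not answered. An absent question, answer or public value ranges over a one-element set. Let
$$b^P_j=\prod_{i\le j}|\mathcal X^P_i|/|\mathcal W_i|.$$
Intuitively, this counts the possible private states of $P$ after round $j$. Let $n_j\ge2$ be the least integer that bounds $|\mathcal X^P_j|,|\mathcal A^P_j|,|\mathcal W_j|$ and $b^P_j$ for both provers. The *size* of the game is $\prod_{j\le R+1}n_j$.

**Definition.** A *perfect strategy* is a set of $K$ accepting transcripts, each labeled by public values $w_j\in\mathcal W_j$, such that within this set:

- each of the tuples $x^A_{\le R+1}$, $x^B_{\le R+1}$ and $w_{\le R+1}$ determines the transcript; and
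- for $j\le R$ and each $P$, the tuple $x^P_{\le j}$ determines $a^P_j$ and $w_j$.

A large routing will only give us the following weaker object.

**Definition.** A *$g$-relaxed strategy* is a random accepting transcript together with random variables $V^P_j$ for $j\le R$, called *views*, such that for all $P$ and $j$:

- **(R1)** $V^P_j$ determines $x^P_j$, $a^P_j$ and the earlier views of $P$.
- **(R2)** The pair $(x^P_{\le j},a^P_j)$ lies in a set $T^P_j$ of size at most $gb^P_j$. This set is determined by $V^A_j$, and it is also determined by $V^B_j$.
- **(R3)** If a set $\mathcal B\subseteq\prod_{i>j}\mathcal X^P_i$ is determined by $V^P_j$ and always has density at most $\delta$, then $\Pr[x^P_{>j}\in\mathcal B]\le g\delta$.

**Theorem 3.1.** *There is a constant $c_0$ with the following property. Given an $R$-round game of size $s$ and an integer $h\ge2$, one can construct in time $(sh^R)^{O(1)}$ an integer $k^*$ and an instance of NDP-Grid with $K\le N\le(sh^R)^{O(1)}$ vertices, such that:*

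- *if the game has a perfect strategy, then $k^*$ demand pairs can be routed, even in the corresponding wall; and*
- *if $h\ge c_08^R\log^2N$ and at least $k^*/h$ demand pairs can be routed in the grid, then the game has an $h^5$-relaxed strategy.*

## 4 The Hardness Proof

Our main tool is the following lemma. We prove it in Section 4.1, after completing the hardness proof.

**Lemma 4.1.** *There is an absolute constant $0<\tau<1/10$ such that the following holds for $k\ge2$ and $1\le c,d\le Q^\tau$. Let $T\subseteq F^k\times F$ have size at most $Q^{k+\tau}$. Then there are polynomials $f_{x,v}$ of degree at most $d$, one for each $(x,v)\in T$, with this property. For every $z\in(F^k)^c$, for all $(\xi,\theta)$ outside a set of density $Q^{-\tau}$, and for every bivariate $p$ of degree at most $d$, the positions $r$ with*
$$(\Gamma(r),p(r))\in T\quad\text{and}\quad f_{\Gamma(r),p(r)}\circ\Gamma\ne p$$
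*have density at most $Q^{-\tau}$.*

**The initial test.** Consider a 3SAT formula with $n$ variables. Name the variables by points of $H^{k_0}$, where $H\subseteq F$ and $|H|^{k_0}\ge n$. For $b\in\{0,1\}^3$, let $\chi_b(u_1,u_2,u_3)$ have individual degrees less than $|H|$. On $H^{3k_0}$ it equals 1 if "$u_1=b_1$ or $u_2=b_2$ or $u_3=b_3$" is a clause, and 0 otherwise.

For a polynomial $f$ in $k_1=3k_0+1$ variables, consider the eight identities
$$\chi_b(u)\prod_{i=1}^3\big(f(0,u_i,0,0)-b_i\big)=\sum_{\ell=1}^{3k_0}Z_H(u^{(\ell)})\,f(\langle b,\ell\rangle,u),$$
where the $\langle b,\ell\rangle$ are distinct nonzero field elements. The *initial test* checks them at a point $u\in F^{3k_0}$. It reads $f$ at a tuple $z(u)$ of $c_1=24k_0+3$ points.

If the formula is satisfiable, Fact 2.2 gives a polynomial $f_1$ of degree at most $d_1=30k_0|H|$ that satisfies the identities. Conversely, if $f$ satisfies them, then setting $u$ to true exactly when $f(0,u,0,0)=1$ satisfies the formula. So for an unsatisfiable formula, a polynomial of degree at most $d$, where $d\ge d_1$, passes on a set of density at most $4d/Q$.

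**Parameters.** For $j\ge2$ let $k_j=4$ and $c_j=1$. Define
$$e_j=\Big\lceil\sqrt{(c_j+1)d_j}\Big\rceil,\qquad d_{j+1}=4e_j,$$
and let $R$ be the first index $j\ge 2$ with $d_j\le400$. For $j\ge2$ we have $d_{j+1}\le10\sqrt{d_j}$, so $d_j\le100(d_2/100)^{2^{2-j}}$. Hence $R=O(\log\log(k_0|H|))$.

Let $d^*_R=400$ and $d^*_j=e_jd^*_{j+1}+c_j$. Then $d_j^*\ge d_j$, and
$$d_2^*\le400\prod_{j=3}^Rd_j\le400\cdot100^Rd_2 .$$
Thus $d_1^*\le(k_0|H|)^{O(1)}$. We require $Q\ge(k_0|H|)^{C_1}$ for a large constant $C_1$, so that every $c_j$ and $d^*_j$ is at most $Q^\tau$.

**The game.** The verifier chooses $r_0\in F^{3k_0}$ and sets $z_1=z(r_0)$. For $1\le j<R$ it chooses $\xi_j,\theta_j\in F^{k_j}$, which define a surface $\Gamma_j$ through $z_j$, and a position $r_j=(s_j,\lambda_j)$. It sets
$$x_j=\Gamma_j(r_j),\qquad z_{j+1}=(s_j,\ s_j^{e_j},\ \lambda_j,\ \lambda_j^{e_j})\in F^4 .$$
Let $P_j=A$ for odd $j$ and $P_j=B$ for even $j$.

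| Round | Question to $P_j$ | Answer | Question to $\bar P_j$ | Answer | Public value |
|---|---|---|---|---|---|
| $j=1$ | $x_1$ | $v_1\in F$ | $r_0$ | $y_1\in F^{c_1}$ | none |
| $1<j<R$ | $\xi_{j-1},\theta_{j-1},x_j$ | $v_j\in F$ | $r_{j-2},\theta_{j-1},r_{j-1}$ | $y_j\in F$ | $r_{j-2},\xi_{j-1},\theta_{j-1}$ |
| $j=R$ | $\xi_{R-1},\theta_{R-1}$ | $f_R$ | $r_{R-2},\theta_{R-1},r_{R-1}$ | $y_R\in F$ | $r_{R-2},\xi_{R-1},\theta_{R-1}$ |

Here $f_R$ is a 4-variate polynomial of degree at most 400. In round $R+1$, prover $P_R$ receives $r_{R-1}$, which is also the public value.

A transcript is accepting if its questions come from one choice of the verifier, the initial test at $r_0$ accepts the values $y_1$, and
$$v_j=I_{y_j}(s_j)+Z_{[c_j]}(s_j)\,y_{j+1}\quad(1\le j<R),\qquad f_R(z_R)=y_R.\tag{1}$$

By induction, the first $j$ questions of $P_j$ are in bijection with $(w_{\le j},x_j)$, where $x_R$ is absent. Those of $\bar P_j$ are in bijection with $(w_{\le j},r_{j-1})$. The induction uses the bijection between $\xi_{j-1}$ and $x_{j-1}$. In particular, $b_j^{P_j}=Q^{k_j}$ for $j<R$, and the game has size $Q^{O(k_0+R)}$.

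**Lemma 4.2.** *If the formula is satisfiable, the game has a perfect strategy.*

**Proof.** Suppose that $f_j$ has degree at most $d_j$ and is determined by $w_{\le j}$. The provers answer $v_j=f_j(x_j)$ and $y_j=f_j(z_j)$.

The polynomial $f_j\circ\Gamma_j-I_{y_j}(s)$ vanishes whenever $s\in[c_j]$, so it is divisible by $Z_{[c_j]}(s)$. The quotient has degree less than $e_j^2$. Writing exponents in base $e_j$, we express it as $f_{j+1}(s,s^{e_j},\lambda,\lambda^{e_j})$ with $\deg f_{j+1}\le d_{j+1}$. Then $w_{\le j+1}$ determines $f_{j+1}$, and (1) holds. ∎

**Lemma 4.3.** *If the formula is unsatisfiable, the game has no $g$-relaxed strategy with $g\le Q^{\tau/2}$.*

**Proof.** Suppose it has one. For $j<R$, let $T_j$ be the projection of $T_j^{P_j}$ to the coordinates $(x_j,v_j)$. Apply Lemma 4.1 to $T_j$ with degree $d_j^*$, and let $\tilde f_j=f_{x_j,v_j}$. Let $\tilde f_R=f_R$. Each $\tilde f_j$ is determined by $V_j^{P_j}$.

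Let $\mathcal G_j$ be the event that $\tilde f_j(z_j)=y_j$. By (1), $\mathcal G_R$ always holds. Fix $j<R$, write $P=P_{j+1}$, and put
$$p(s,\lambda)=I_{y_j}(s)+Z_{[c_j]}(s)\,\tilde f_{j+1}(s,s^{e_j},\lambda,\lambda^{e_j}).$$
This polynomial has degree at most $d_j^*$. If $\mathcal G_{j+1}$ holds, then $p(r_j)=v_j$. If $\tilde f_j\circ\Gamma_j=p$, then substituting $s\in[c_j]$ shows that $\mathcal G_j$ holds. So on $\mathcal G_{j+1}\setminus\mathcal G_j$, one of the two exceptions of Lemma 4.1 occurs.

- The exceptional set for $(\xi_j,\theta_j)$ depends on $T_j$ and $z_j$. These are determined by $V_j^P$, and $P$ receives $(\xi_j,\theta_j)$ in round $j+1$.
- The exceptional set for $r_j$ depends on $T_j,\Gamma_j$ and $p$. These are determined by $V^P_{j+1}$, and $P$ receives $r_j$ in round $j+2$.

By (R3), $\Pr[\mathcal G_{j+1}\setminus\mathcal G_j]\le2gQ^{-\tau}$.

On $\mathcal G_1$, the polynomial $\tilde f_1$ passes the initial test at $r_0$. It is determined by $V_1^A$, and $A$ receives $r_0$ in round 2. Hence $\Pr[\mathcal G_1]\le4gd_1^*/Q$. Altogether $1\le2RgQ^{-\tau}+4gQ^{\tau-1}$, which is false because $R=O(\log\log Q)$. ∎

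**Running time and the hardness factor.** Apply Theorem 3.1 with $h=\lfloor Q^{\tau/10}\rfloor$. The running time and the number of vertices are $Q^{O(k_0+R)}$. The condition $h\ge c_08^R\log^2N$ holds when $C_1$ is large enough. So an $h$-approximation decides the formula, and
$$h=N^{\Omega(1/(k_0+R))}.$$

For Theorem 1.1, take $k_0=\lceil\log\log n\rceil$, $|H|=\lceil n^{1/k_0}\rceil$, and the least permitted prime $Q$. Then $R=O(\log\log n)$ and $Q=n^{O(1/\log\log n)}$, so the reduction takes polynomial time. Since $N\ge K\ge n$, we get $h=N^{\Omega(1/\log\log N)}$.

For Theorem 1.2, fix $\delta>0$ and take $k_0=1$, $|H|=n$ and $Q=\Theta(2^{n^\delta})$. The reduction takes time $2^{O(n^\delta\log\log n)}$. For large $n$ we have $\log\log\log N\ge\frac12\log\log n$. Thus $h\ge N^{c/\log\log\log N}$ with $c$ independent of $\delta$. As $\delta$ is arbitrary, the theorem follows.

### 4.1 Decoding a Short List — Proof of Lemma 4.1

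Let $\tau=1/(80C_0)$ and $\eta=Q^{-1/10}/2$. Call $x\in F^k$ *crowded* if $T$ contains more than $Q^{4\tau}$ pairs $(x,v)$. Crowded points have density at most $Q^{-3\tau}$. Cover the rest of $T$ by the graphs of at most $Q^{4\tau}$ functions $f:F^k\to F$, and assign each pair to one function that covers it.

For such a function $f$, let $\mathcal L_f$ contain all polynomials of degree at most $d$ that agree with $f$ on density at least $\eta$. Two of them agree on density at most $d/Q$, so inclusion–exclusion gives $|\mathcal L_f|=O(1/\eta)$. Call $x$ *explained* if a member of $\mathcal L_f$ equals $f(x)$ at $x$. For a pair $(x,v)$ assigned to $f$, let $f_{x,v}$ be such a member if one exists. In all other cases let $f_{x,v}=0$.

Let $f'$ equal $f$ at unexplained points and $(x^{(1)})^{d+1}$ at explained points. Every polynomial of degree at most $d$ agrees with $f'$ on density at most $\eta+(d+1)/Q<Q^{-1/10}$. By Theorem 2.3, the expected maximum agreement of $f'$ on a random line is less than $Q^{-8\tau}$.

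Fix $z$. For each $s\notin[c]$, the line $\Gamma(s,\cdot)$ is uniformly random. A position $r$ counted in the lemma is of one of three kinds:

1. The point $\Gamma(r)$ is crowded.
2. For one of the functions $f$, we have $f'(\Gamma(r))=p(r)$.
3. The position $r$ is a root of a nonzero polynomial $\hat f\circ\Gamma-p$, with $\hat f$ in one of the lists.

Take the maximum over $p$ of the density of counted positions. Its expectation over $(\xi,\theta)$ is at most
$$Q^{-3\tau}+Q^{4\tau}Q^{-8\tau}+O\big(Q^{4\tau}\eta^{-1}cd/Q\big)\le Q^{-2\tau}.$$
Markov's inequality completes the proof. ∎

## 5 From Games to NDP on Grid Graphs

In this section we prove Theorem 3.1.

### 5.1 The Construction

For $j\le R$, choose a prime $p_j$ between $(hn_j)^{13}$ and $2(hn_j)^{13}$. Regard the answers of round $j$ as elements of $\mathbb F_{p_j}$.

An *item* is an accepting transcript together with the following data for each $j\le R$:

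- an element $c_j\in\mathbb F_{p_j}$;
- two nonzero elements $\zeta^A_j,\zeta^B_j\in\mathbb F_{p_j}$;
- an integer $0\le\mu_j<M_j$, where $M_j$ is defined below.

Its *tags* and *addresses* are
$$t^P_j=c_j\zeta^P_j+a^P_j,\qquad \ell^P_j=(x^P_j,\ \zeta^{\bar P}_{j-1},\ \zeta^P_j,\ t^P_j).$$
Addresses are defined for $1\le j\le R+1$, omitting entries that do not exist. Let $\mathcal L^P_j$ be the full product set in which $\ell^P_j$ lies, and let $M_{j-1}=\max_P|\mathcal L^P_j|$.

The item's *level-$j$ node* on side $P$ is $(\ell^P_1,\mu_1,\dots,\mu_{j-1},\ell^P_j)$. Nodes of level $R+1$ are *leaves*. The number of possible leaves on each side is
$$k^*=K\prod_{j=1}^Rp_j(p_j-1)^2M_j .$$

Let $\mathcal K_j$ be the set of all tuples $(w_j,\zeta^A_{j-1},\zeta^B_{j-1},c_j)$, again omitting entries that do not exist. Let $D_j=\prod_{i=j}^RM_i|\mathcal K_{i+1}|$. Comparing the products shows that
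$$\text{a level-$j$ node on side $P$ has }\ \frac{D_j}{b^P_j(p_j-1)}\ \text{ leaves below it}\qquad(j\le R).\tag{2}$$

Identify each of the sets $\mathcal L^P_j$ and $\mathcal K_j$ with an interval of integers starting at 0. Define scales by
$$U_{R+1}=2,\qquad L_j=4|\mathcal K_j|U_j,\qquad U_{j-1}=M_{j-1}L_j .$$
Then $U_j=O(4^RD_j)$. The grid has side $4U_0=(sh^R)^{O(1)}$.

We place a leaf of side $A$ in row $2+\sum_j\ell_jL_j$ and column $L_1+\sum_j\mu_jL_{j+1}$. Leaves of side $B$ are placed by the same rule, $U_0$ rows lower. Each item contributes the demand pair formed by its two leaves.

By induction from the last level, the leaves below a level-$j$ node lie in a square of side length $U_j$, which we call its *box*. The top-left corners of distinct level-$j$ boxes differ by a nonzero multiple of $L_j$ in some coordinate. So these boxes are disjoint.

### 5.2 From Strategies to Routing

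Take the $k^*$ items whose transcripts belong to a perfect strategy. Every leaf belongs to exactly one of them: its questions determine the transcript, and its tags then determine the $c_j$.

For these items let $\kappa_j=(w_j,\zeta^A_{j-1},\zeta^B_{j-1},c_j)$. On either side, $\ell^P_{\le j}$ determines $\kappa_j$. The *offset* of an item is
$$o=\sum_j\kappa_jU_j+\sum_j\mu_jL_{j+1}.$$
This is a mixed-radix expansion, so the offsets are distinct even integers in $[0,L_1)$.

A row $i$ that contains leaves determines the side and all addresses. It therefore determines the even number $\sigma(i)=\sum_j\kappa_jU_j<L_1/4$.

Consider two such rows on one side whose addresses first differ at level $j$. They are at least $L_j-U_j\ge L_j/2$ apart, while their values of $\sigma$ differ by less than $L_j/4$. The same bounds hold with $j=1$ for rows on different sides. All these rows have even index. Hence $\sigma$ extends to the intermediate rows, with values in $[0,L_1/4]$ and $|\sigma(i+1)-\sigma(i)|=1$.

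The path of an item visits $(i,L_1+o-\sigma(i))$ in each row $i$ between its terminals. From each such vertex it steps down and then one step sideways. In the rows of its own leaves, the column is $L_1+\sum_j\mu_jL_{j+1}$, so the path joins its demand pair.

In each row a path uses at most two consecutive columns, and the paths lie on translates of one curve by distinct even offsets. So they are disjoint. Since $\sigma(i)\equiv i\pmod2$, all their vertical edges belong to the wall.

### 5.3 From Routing to Strategies

Choose one item for each routed pair, obtaining a set $S$ of at least $k^*/h$ items with distinct leaves. The *level-$j$ graph* has the level-$j$ nodes as vertices and the items of $S$ as edges.

**Claim 5.1.** *We can delete at most half of $S$ so that, for every $j\le R$, each component of the level-$j$ graph has at most $hD_j$ items.*

**Proof.** Fix $j$ and $S'\subseteq S$. Place a vertex at a generic point of each level-$j$ box used by $S'$. Join it by straight segments to the terminals of $S'$ in that box, and regard each routing path as one edge.

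A box contains $O(U_j)$ routed terminals, since their paths leave it through distinct boundary vertices. Each segment crosses $O(U_j)$ grid edges, and there are no other crossings. By Theorem 2.1, deleting $O(\sqrt{U_j|S'|})$ items splits this graph into two parts, each with at most two thirds of the vertices.

Recurse on every part with more than $hD_j$ items. The depth is $O(\log N)$, and each depth loses an $O(2^R/\sqrt h)$ fraction of the items. Over all $j$, the lost fraction is $O(R2^R\log N/\sqrt h)\le1/2$. ∎

Fix the remaining set $S$ and its components. We use one observation repeatedly: a set of leaves of density $\delta$ on one side meets at most $\delta k^*$ items.

Fix $j\le R$ and $P$, and write $p=p_j$. Call a level-$j$ node on side $P$ *heavy* if $S$ uses at least an $h^{-2}$ fraction of its leaves. By (2), a component has at most $h^3b^P_j(p-1)$ heavy nodes on side $P$.

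Call a pair $(c,a)$ *rich* in a component if, for at least $(p-1)/(hn_j)^2$ values of $\zeta$, the component has a heavy node on side $P$ with $(\zeta^P_j,t^P_j)=(\zeta,c\zeta+a)$. Distinct lines share at most one point. So $\Lambda=2h^5n_j^3$ rich lines would cover at least
$$2h^3n_j(p-1)-\Lambda^2/2>h^3n_j(p-1)$$
points, which is impossible. Thus a component has fewer than $\Lambda$ rich pairs.

We discard an item in each of the following cases.

1. Its level-$j$ node on side $P$ is not heavy.
2. More than $h^5b^P_j$ heavy nodes on side $P$ of its component have its value of $\zeta^P_j$.
3. Its node is heavy, but its pair $(c_j,a^P_j)$ is not rich.
4. Two rich lines of its component intersect above $\zeta^P_j$.

Case 1 concerns a set of leaves of side $P$ of density at most $h^{-2}$.

For the other cases, fix the item's level-$j$ node on side $\bar P$. This fixes the component, and $\zeta^P_j$ is uniform over the leaves below that node. Case 2 excludes at most an $h^{-2}$ fraction of the values of $\zeta^P_j$. The fixed node leaves at most $n_j$ possibilities for $c_j$, hence at most $n_j^2$ for $(c_j,a^P_j)$. So Case 3 also excludes at most an $h^{-2}$ fraction. Case 4 excludes a fraction at most $\Lambda^2/(p-1)\le h^{-2}$.

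Over all $j$ and $P$ we discard at most $8Rk^*/h^2$ items, so at least $k^*/(4h)$ survive. Choose a survivor uniformly at random. Let $V^P_j$ consist of its level-$j$ node on side $P$ together with $\zeta^{\bar P}_j$.

- The pair $(c_j,a^P_j)$ is the only rich line through $(\zeta^P_j,t^P_j)$. So the node determines $a^P_j$, which gives (R1).
- Let $T^P_j$ collect the pairs $(x^P_{\le j},a^P_j)$ of all survivors with the same level-$j$ component and the same $\zeta^P_j$. Either view determines this set, and Case 2 bounds its size by $h^5b^P_j$. This gives (R2).
- The event in (R3) concerns a set of leaves of density at most $\delta$. Its probability is at most $4h\delta\le h^5\delta$.

This completes the proof of Theorem 3.1. ∎

## 6 Hardness of NDP and EDP on Wall Graphs

Replace the grid of Theorem 3.1 by its wall. The routing of Section 5.2 lies in the wall, and every routing in the wall is a routing in the grid. So the gap for NDP is unchanged.

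For EDP we follow [CKN18]. In a graph of maximum degree three, two edge-disjoint paths can meet only at an endpoint of one of them, and each vertex lies on at most three paths. Among $k$ edge-disjoint paths there are thus at most $4k$ intersecting pairs. By Turán's theorem, at least $k/9$ of the paths are node-disjoint. The gap drops by a factor of at most 9.

All our reductions use Theorem 3.1, so this proves Theorem 1.4.

## 7 Reductions with a Polynomial Gap

### 7.1 From Projection Games — Proof of Theorem 1.3(a)

A projection game is a bipartite graph on vertex sets $X,Y$, in which each edge specifies the label of its endpoint in $X$ as a function of the label of its endpoint in $Y$. Its value is the largest fraction of edges that a labeling can satisfy.

We use the Projection Games Conjecture [Mos15] in the following form. *For some $\gamma>0$, it is NP-hard to distinguish value 1 from value at most $n^{-\gamma}$, for biregular projection games with $n$ edges and $n^{O(1)}$ labels.*

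In round 1, prover $A$ receives $x\in X$ and answers with a label. In round 2, prover $B$ receives $y\in Y$ and answers with a label. In round 3, each receives the index of an edge at its own vertex, and this edge is the only public value. A transcript is accepting if both indices name the same edge and the labels satisfy it. A labeling of value 1 gives a perfect strategy.

Suppose that the value is at most $g^{-9}$, where $g=n^{\gamma/9}$, and that there is a $g$-relaxed strategy. The set $T=T_1^A$ contains at most $g|X|$ vertex–label pairs. Let $\alpha(y)$ be the maximum, over labels of $y$, of the fraction of edges at $y$ that some pair of $T$ satisfies.

At most a $g^{-4}$ fraction of $X$ has more than $g^5$ labels in $T$. Labeling the other vertices randomly from $T$ shows that $\mathbf E_y\alpha(y)\le g^{-4}+g^5g^{-9}$. So $\alpha(y)\le g^{-2}$ outside a set of density $2g^{-2}$. Applying (R3) to $V_1^B$ and to $V_2^B$ gives $1\le2/g+1/g$, a contradiction. Theorem 3.1 with $h=\lfloor g^{1/5}\rfloor$ finishes the proof. ∎

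### 7.2 From 3SAT — Proof of Theorem 1.3(b)

We state four lemmas and prove them in Section 7.3. Hidden constants may now depend on $C$, and $\operatorname{dist}$ denotes Hamming distance.

**Lemma 7.1.** *For every $C$ there are constants $k,c$ such that the following holds with $\beta=1/(20k)$. From a 3SAT formula with $n$ clauses and a prime $Q\ge\log n$, one can construct in time $\mathrm{poly}(n,Q)$ at most $cm$ tests on $m$ unknown $k$-variate polynomials, where $\sqrt n\le m\le n/\log^{C+1}n$. Each test draws its own uniform point of $F^{k-1}$ and reads one or two unknowns at points determined by it. Each unknown is read at $c$ points in total. Moreover:*

- *If the formula is satisfiable, some polynomials of degree $O(\log^{1/3}n)$ always pass all tests.*
- *Otherwise, take any polynomials of degree at most $d$, where $d\ge\log^{1/3}n$, and any set $I$ of at least $\beta m$ unknowns. At least $\beta m/3$ tests read only unknowns in $I$ and pass with probability $O(d/Q)$ each.*

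**Lemma 7.2.** *Fix $k,c$, and let $\beta=1/(20k)$ and $1\le d\le Q^{1/(100k)}$. Let $T\subseteq F^k\times F$ have size at most $Q^{k+1/2}$. One can assign to each $\omega\in T$ a polynomial $f_\omega$ of degree at most $d$ and a set $\Theta_\omega\subseteq F^k$ of density at most $Q^{-\beta}$, with this property. For every surface $\Gamma$ with parameters $\xi,\theta$, and every $p$ of degree at most $d$, the positions $r$ with*
$$\omega:=(\Gamma(r),p(r))\in T,\qquad\theta\notin\Theta_\omega,\qquad f_\omega\circ\Gamma\ne p$$
*have density at most $Q^{-\beta}$.*

**Lemma 7.3.** *For every $\eta'>0$ there is $\delta>0$ such that the following holds for large $t$. Let $\mathcal R\subseteq\{0,1\}^t\times\{0,1\}^t$ satisfy*
$$\operatorname{dist}(w,\tilde w)\le\operatorname{dist}(w',\tilde w')+\delta t\quad\text{for all }(w,w'),(\tilde w,\tilde w')\in\mathcal R .$$
*Then there are a permutation $\phi$ of $[t]$ and $b\in\{0,1\}^t$ such that at most $2^{(1-\delta)t}$ strings $w$ occur in a pair $(w,w')\in\mathcal R$ with $\operatorname{dist}(w,(w'\circ\phi)\oplus b)>\eta't$.*

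**Lemma 7.4.** *Fix $\kappa>0$. For a finite set $\mathcal M$ and a sufficiently large $D\ge(100/\kappa)\log_2|\mathcal M|$, there is a map $E:\mathcal M\to\{0,1\}^D$ with the following properties. For all $J\subseteq[D]$ with $|J|\ge\kappa D$, all $\psi:J\to[D]$ and all $b\in\{0,1\}^J$:*

1. *fewer than $D$ elements $\mu$ have $E(\mu)|_J$ within distance $|J|/4$ of $b$;*
2. *at most $4D^2$ elements $\mu$ have $E(\mu)|_J$ within distance $|J|/4$ of $(E(\mu')\circ\psi)\oplus b$ for some $\mu'\ne\mu$.*

**Parameters.** Apply Lemma 7.1 with a prime $Q=\Theta((\log n)^{100k})$. Let $d=\Theta(\log^{1/3}n)$ be at least $\log^{1/3}n$, and at least $c+1$ times the degree bound in the satisfiable case. Set
$$\eta=\beta^2/4,\qquad\pi=\frac{\eta}{8(c+3)},\qquad\kappa=\frac{\pi\eta}{64},\qquad\eta'=\frac{\kappa\eta}{16},$$
and take $\delta$ from Lemma 7.3.

A *message* is a triple $(r,v,y)\in\mathcal M=F^2\times F\times F^c$. It *fits* a bivariate polynomial $p$ if $v=p(r)$ and $y=(p(\ell,0))_{\ell\in[c]}$. Let
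$$D=\big\lceil\max(100/\kappa,\,2/\delta)\log_2|\mathcal M|\big\rceil,\qquad t=mD .$$
We find the map $E$ of Lemma 7.4 by exhaustive search, in time $2^{\mathrm{polylog}\,n}$.

A *table* is a sorted list of $m$ bivariate polynomials of degree at most $d$. There are $n^{o(1)}$ such polynomials, so there are at most $(m+1)^{n^{o(1)}}\le2^m$ tables.

Finally, let $q$ be a sufficiently large constant. For $X\in[q]^{[t]\times\{0,1\}}$ and $w\in\{0,1\}^t$, write $X[w]=(X_{a,w_a})_{a\in[t]}$. Let $\bar w$ be the complement of $w$.

**The game.** Let $u$ collect the random points of all tests, and let $z_i$ be the $c$ points at which unknown $i$ is read. Parameters $\xi_i,\theta_i$ define a surface $\Gamma_i$ through $z_i$. Let $r_i$ be a position, and let $x_i=\Gamma_i(r_i)$. Symbols without a subscript denote tuples over $i\in[m]$. Let $v\in F^m$, let $X,Y\in[q]^{[t]\times\{0,1\}}$, and let $\rho,\rho'\in\{0,1\}^t$.

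| Round | Question to $A$ | Answer | Question to $B$ | Answer |
|---|---|---|---|---|
| 1 | $x$ | $v$ | none | none |
| 2 | none | none | $u,\xi,\theta,X$ | $Y$ and a table $(p'_1,\dots,p'_m)$ |
| 3 | $u,\theta,r,\rho,Y[w']$ | $X[w]$ | $\rho$ | $\rho'$ |
| 4 | $X[\bar w]$ | | $r$ | |

A transcript is accepting if it has this form for some $y_1,\dots,y_m\in F^c$ and messages $\mu'_1,\dots,\mu'_m$ such that:

- all tests accept the values $y_i$;
- each $\mu'_j$ fits $p'_j$;
- $w=\rho\oplus\sigma$ and $w'=\rho'\oplus\sigma'$, where $\sigma=(E(\mu_i))_{i\le m}$ with $\mu_i=(r_i,v_i,y_i)$, and $\sigma'=(E(\mu'_j))_{j\le m}$.

We fix one such choice for each accepting transcript. The only public value is in round 4, and it consists of all of $B$'s questions. The game has $R=3$ and size $2^{O(t)}$, and its transcripts can be listed in time $2^{O(t)}$.

**Completeness.** Let $f_1,\dots,f_m$ always pass the tests. Put $v_i=f_i(x_i)$ and $y_i=f_i(z_i)$.

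Prover $B$ sorts the polynomials $f_i\circ\Gamma_i$ into a table, breaking ties by index. This permutes the $m$ blocks of length $D$ in $[t]$. Applying that permutation to $X$, $\rho$ and the messages $\mu_i$ gives $Y$, $\rho'$ and the messages $\mu'_j$. Then $Y[w']$ is the permuted $X[w]$.

In round 3, prover $A$ can recover $\xi$, hence the permutation, $w$ and $X[w]$. Its last question reveals the rest of $X$. This is a perfect strategy.

**Soundness.** Suppose that the formula is unsatisfiable and that there is a $g$-relaxed strategy with $g=2^{\epsilon_0t}$, for a small constant $\epsilon_0$. Since $t=\Theta(m\log Q)$, we may assume $g\le\min(2^t,Q^{m/4})$.

Call an event *negligible* if (R3) bounds its probability by $g2^{-\Omega(t)}$, with a hidden constant independent of $\epsilon_0$. We cover all outcomes by a constant number of negligible events, which is a contradiction for small $\epsilon_0$.

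**Step 1 [Entropy estimates].** Let $\delta'=\delta/10$, and let $T$ be the projection of $T_2^B$ to $Z=(X,Y)$. For large $q$ we have $|T|\le q^{(2+\delta')t}$. For a set $U$ of coordinates of $Z$, let $\nu(U)$ be the fraction of $T$ that agrees with $Z$ on $U$. The function $\mathsf h(U)=-\log_q\nu(U)$ is monotone.

Let $U(w,w')$ be the coordinates of $X[w]$ and $Y[w']$. Let $S(w,w')$ be those of $X[\bar w]$ and $Y[w']$. Outside negligible events:

- (a) $\mathsf h(J)\ge|J|-\delta't$ for every $J\subseteq S(w,w')$;
- (b) $\mathsf h(U(w,w'))\le t+2\delta't$;
- (c) $\mathsf h(U\cup\tilde U)+\mathsf h(U\cap\tilde U)\le\mathsf h(U)+\mathsf h(\tilde U)+3\delta't$ for all $U,\tilde U$.

For (a), note that $V_2^A$ determines $T$, and that the entries of $Z$ on $S(w,w')$ are later questions to $A$. For fixed $w,w',J$, fewer than $q^{|J|-\delta't}$ strings on $J$ violate (a). So the violating questions have density at most $16^tq^{-\delta't}$.

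For (b), note that $V_3^A$ determines $T$, $X[w]$ and $Y[w']$. If (b) fails, fewer than $q^{(1-\delta')t}$ members of $T$ have these entries. A union bound over $w,w'$ confines the last question $X[\bar w]$ to density $4^tq^{-\delta't}$.

For (c), the average of $\nu(U)\nu(\tilde U)/\big(\nu(U\cup\tilde U)\nu(U\cap\tilde U)\big)$ over $Z\in T$ is at most 1. By Markov's inequality, at most $2^{8t}q^{(2-2\delta')t}$ members of $T$ violate (c). Given $V_2^A$, they confine the later questions of $A$ to density $2^{10t}q^{-2\delta't}$.

**Step 2 [Extracting a permutation].** Let $\mathcal R$ be the set of *all* pairs $(w,w')$ that satisfy (a) and (b), or the empty set if (c) fails. It is determined by $V_2^B$.

Take two pairs in $\mathcal R$, and let $U=U(w,w')$ and $\tilde U=U(\tilde w,\tilde w')$. The union $U\cup\tilde U$ contains $t+\operatorname{dist}(w,\tilde w)$ coordinates of $S(w,w')$. The intersection contains $t-\operatorname{dist}(w',\tilde w')$ of them. So (a)–(c) give
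$$\operatorname{dist}(w,\tilde w)\le\operatorname{dist}(w',\tilde w')+9\delta't .$$

Apply Lemma 7.3. The string $\sigma$ has at most $|\mathcal M|^m\le2^{\delta t/2}$ possible values. If $w$ is one of the exceptional strings, the later question $\rho=w\oplus\sigma$ therefore lies in a set of density at most $2^{-\delta t/2}$ determined by $V_2^B$. This is negligible. Otherwise,
$$\operatorname{dist}\big(\sigma,(\sigma'\circ\phi)\oplus b^*\big)\le\eta't,\qquad\text{where } b^*=b\oplus\rho\oplus(\rho'\circ\phi).\tag{3}$$
Both $\phi$ and $b^*$ are determined by $V_3^B$.

**Step 3 [Extracting bivariate polynomials].** Call block $i$ *aligned* if $\phi$ maps at least $\kappa D$ of its coordinates into a single block $j(i)$. In that case let $p_i=p'_{j(i)}$, and otherwise let $p_i=0$. The $p_i$ are determined by $V_3^B$. We show that, outside a negligible event, $\mu_i$ fits $p_i$ for all but $\eta m$ indices.

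Form a set $\mathcal J$ by including each block independently with probability $\pi$. For an unaligned block, the number of coordinates mapped into $\mathcal J$ has mean $\pi D$ and variance at most $\pi\kappa D^2$. It is below $\kappa D\le\pi D/2$ with probability at most $4\kappa/\pi=\eta/16$. So we can fix $\mathcal J$, depending only on $\phi$, with $|\mathcal J|\le2\pi m$ and at most $\eta m/4$ such failing blocks. By (3), at most $\eta m/4$ blocks contain more than $\kappa D/4$ errors.

Consider any other block $i$.

- If it is aligned, then by Lemma 7.4(2) either $\mu_i=\mu'_{j(i)}$, which fits $p_i$, or $\mu_i$ lies in a list of size at most $4D^2$ determined by $V_3^B$.
- If it is unaligned, then by Lemma 7.4(1) $\mu_i$ lies in a list of size at most $D$, determined by $V_3^B$ and the messages $\mu'_j$ with $j\in\mathcal J$.

If more than $\eta m$ messages fail to fit, then at least $\eta m/2$ of the positions $r_i$ lie in these lists. Given $V_3^B$, this confines $r$ to density at most
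$$|\mathcal M|^{2\pi m}\,2^m\,(8D^2/Q^2)^{\eta m/2}\le2^mQ^{-\eta m/4},$$
which is negligible.

**Step 4 [Extracting the unknowns].** Write $\omega_i=(x_i,v_i)$. The sequence $(\omega_1,\dots,\omega_m)$ lies in $T_1^A$, which has size at most $Q^{(k+1/4)m}$.

Among the members of $T_1^A$ that begin with $\omega_1,\dots,\omega_{i-1}$, let $T_i$ be the set of next entries that have frequency at least $Q^{-k-1/2}$. If there are no such members, $T_i$ is empty. Then $|T_i|\le Q^{k+1/2}$. The frequencies of the actual entries multiply to $1/|T_1^A|$. Hence $\omega_i\in T_i$ for at least $m/(4k+2)\ge3\beta m$ indices.

For these indices, let $\tilde f_i$ and $\Theta_i$ be the objects that Lemma 7.2 assigns to $\omega_i\in T_i$. For the others, let $\tilde f_i=0$ and $\Theta_i=\emptyset$. All of them are determined by $V_1^A$. Two further events are negligible.

- *At least $\beta m/2$ indices have $\theta_i\in\Theta_i$.* Given $V_1^A$, this confines $\theta$ to density at most $2^mQ^{-\beta^2m/2}$.
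- *Step 3 succeeds, but for at least $\beta m/2$ indices, $r_i$ is an exceptional position of Lemma 7.2 for $(T_i,\Gamma_i,p_i)$.* Fix $V_3^B$, which determines $T_1^A$. Also fix the at most $\eta m$ indices whose messages do not fit, and their values $v_i$. Then $r_1,\dots,r_{i-1}$ determine $T_i$. Exposing the positions in order bounds the density by $2^mQ^{-\beta^2m/2}$. A union bound over the fixed indices and values multiplies this by at most $2^mQ^{\eta m}=2^mQ^{\beta^2m/4}$.

Outside these events, there is a set $I$ of at least $\beta m$ indices for which $\tilde f_i\circ\Gamma_i=p_i$ and $\mu_i$ fits $p_i$. For $i\in I$ we get $y_i=\tilde f_i(z_i)$. So the polynomials $\tilde f_i$ pass, at $u$, every test that reads only unknowns in $I$.

By Lemma 7.1 and a union bound over $I$, given $V_1^A$ this confines $u$ to density $2^m(O(d/Q))^{\beta m/3}$. This last event is also negligible, which is the required contradiction.

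**Running time and the hardness factor.** Apply Theorem 3.1 with $h=\lfloor2^{\epsilon_0t/5}\rfloor$. The running time and $N$ are $2^{O(t)}$, so $h\ge N^\epsilon$ for a constant $\epsilon>0$. Since $t=O(m\log\log n)=O(n/\log^Cn)$, Theorem 1.3(b) follows. ∎

### 7.3 Proofs of the Auxiliary Lemmas

**Proof of Lemma 7.1.** We use Dinur's quasi-linear assignment tester [Din07]. In polynomial time, it turns a circuit of size $s$ into $s\,\mathrm{polylog}\,s$ constraints of arity two, on the Boolean inputs and on auxiliary variables over a constant alphabet. Every accepted input extends to a solution. If an input has relative distance at least $\gamma$ from all accepted inputs, every extension violates an $\Omega(\gamma)$ fraction of the constraints. We run many copies of one tester side by side, in the spirit of the vector-valued constraint systems of [GLR+24].

Let $|H|=\lceil\log^{1/3}n\rceil$. Split the variables, and also the clauses, into groups indexed by $H^{k_0}$, each of size at most $n_0=\lceil3n/|H|^{k_0}\rceil$.

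Consider a circuit with four input blocks. It checks that each block is a codeword of a fixed code of constant relative distance. The first three blocks must encode assignments to $n_0$ variables, and the fourth must encode at most $n_0$ clauses. It accepts if all these clauses hold when their $i$th literals are read from the $i$th assignment. With linear-time encodable codes [Spi96] and sorting networks, it has size $n_0\,\mathrm{polylog}\,n$.

The tester has $m\le n_0\,\mathrm{polylog}\,n$ constraints, with an exponent independent of $k_0$. By duplicating constraints we may assume $m\ge n_0$. A large constant $k_0$ gives the required bounds on $m$.

Take one copy of the tester for each $u=(u_1,\dots,u_4)\in(H^{k_0})^4$.

- Block 4 is fixed. It encodes the clauses of group $u_4$ whose three variables lie in groups $u_1,u_2,u_3$.
- Each coordinate of the code has one unknown function $f$. Its value in block $i\le3$ is $f(u_i,u_i,u_i,u_i)$.
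- Each auxiliary variable has its own unknown function of $u$.

Say that a constraint *holds* if, in every copy, the values it reads lie in their alphabets and satisfy it. For a satisfiable formula all constraints can hold. Conversely, suppose that all but a sufficiently small constant fraction $\gamma_0$ hold. Then every copy decodes uniquely to an accepted input. The assignment decoded for a group is the same in all copies and blocks, so the formula is satisfiable.

Extend all functions to polynomials of degree $O(|H|)$. The allowed values of a constraint are the common zeros of constantly many polynomials of constant degree. By Fact 2.2, each constraint becomes constantly many polynomial identities, with additional unknowns of degree $O(|H|)$.

For every $\lambda>0$, explicit expanders give bounded-degree graphs of any size in which any two sets of density at least $\lambda$ are joined by an edge. Take such a graph on the constraints, with $\lambda=\min(\gamma_0,\beta/3)$. Let *bundle* $i$ consist of the neighbors of constraint $i$.

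The $i$th unknown of the lemma has $k=4k_0+1$ variables. Its restrictions to fixed values of the first variable are private copies of all polynomials used in bundle $i$. One test checks the identities of the bundle at a random point. For each original unknown function, take a second expander, with a much smaller parameter $\lambda'$, on the bundles that use it. For each of its edges, one test compares the two copies at a random point. Pad the number of reads of each unknown to a constant $c$.

The satisfiable case is immediate. In the other case, a test with a false identity passes with probability $O(d/Q)$. Suppose that fewer than $\beta m/3$ tests inside $I$ have a false identity, and delete one bundle from $I$ for each.

For a function with $s$ copies, no expander edge now joins two remaining copies that differ. So all but $3\lambda's$ of its remaining copies are equal. Deleting the bundles of the other copies removes $O(\lambda'm)\le\beta m/3$ bundles in total. At least $\beta m/3$ mutually consistent bundles remain, and they cover all but $\gamma_0m$ constraints. The formula is then satisfiable, a contradiction. ∎

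**Proof of Lemma 7.2.** We use interpolation and power-series lifting, as in [AS03]. Let $\Delta=Q^{1-1/(5k)}$. Give the variables $x$ weight 1 and the variable $v$ weight $d$. There are at least $(\Delta/(k+1))^{k+1}/d>|T|$ monomials of weight at most $\Delta$. So a nonzero polynomial $G(x,v)$ of weight at most $\Delta$ vanishes on $T$. Let $G_j=\partial_v^jG$, and let $G^*(x)$ be the leading coefficient of $G$ in $v$.

For $\omega=(x,v)\in T$, let $j\ge1$ be least with $G_j(\omega)\ne0$. The formal implicit function theorem gives a unique power series centered at $x$, with constant term $v$, that is a root of $G_{j-1}$. Let $f_\omega$ be its truncation to degree $d$. If no such $j$ exists, let $f_\omega=0$.

Put $\theta$ in $\Theta_\omega$ if $G^*$ vanishes on the line $x+F\theta$, or if $G(\cdot,f_\omega(\cdot))$ is a nonzero polynomial that vanishes on this line. This set has density at most $2\Delta/Q\le Q^{-\beta}$.

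Fix $s$ such that $G^*$ does not vanish identically on the line $\Gamma(s,\cdot)$. Other values of $s$ contribute no positions. Since $Q$ is prime and $\Delta<Q$, there is a least $j$ for which $G_j(\Gamma(s,\lambda),p(s,\lambda))$ is a nonzero polynomial in $\lambda$. It has at most $\Delta$ roots.

Take any other $\lambda$ whose point $\omega$ lies in $T$. Then $j\ge1$, and $j$ is the index used to define $f_\omega$. Also, $p(s,\cdot)$ is a root of $G_{j-1}$ along the line. Uniqueness of power-series roots gives $f_\omega\circ\Gamma(s,\cdot)=p(s,\cdot)$, because truncation commutes with restriction to a line through the center. Hence $G(\cdot,f_\omega(\cdot))$ vanishes on the line. If $\theta\notin\Theta_\omega$, it vanishes identically.

So $f_\omega$ is one of the at most $\Delta$ polynomial roots of $G$. Each root $f$ with $f\circ\Gamma\ne p$ accounts for a density $O(d/Q)$ of positions. The total density is $O(d\Delta/Q)\le Q^{-\beta}$. ∎

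**Proof of Lemma 7.3.** Here $o(t)$ denotes a quantity whose ratio to $t$ tends to 0 with $\delta$, for large $t$. We use concentration on the cube: a 1-Lipschitz function deviates from its mean by more than $\lambda t$ with probability at most $2e^{-2\lambda^2t}$.

Call $\mathcal R'\subseteq\mathcal R$ *large* if it has at least $2^{(1-\delta)t-1}$ distinct first coordinates. We may assume that $\mathcal R$ has more than $2^{(1-\delta)t}$ of them. Each $w'$ is paired with at most $2^{o(t)}$ strings $w$. So the second coordinates of a large $\mathcal R'$ have density $2^{-o(t)}$, and a uniform $u\in\{0,1\}^t$ has expected distance $o(t)$ from them.

Let $\Phi(u)$ be the first coordinate of a pair of $\mathcal R$ whose second coordinate is nearest to $u$. The hypothesis and the triangle inequality give two facts.

1. If $u$ and $\tilde u$ are each uniform, then $\mathbf E\operatorname{dist}(\Phi(u),\Phi(\tilde u))\le\mathbf E\operatorname{dist}(u,\tilde u)+o(t)$.
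2. Let $\mathcal R'$ be large, and let $(w,w')\in\mathcal R'$ have $w'$ nearest to $u$. Then $\operatorname{dist}(u,w')$ and $\operatorname{dist}(\Phi(u),w)$ both have expectation $o(t)$.

For a 1-Lipschitz function $\psi$, the pairs with $|\psi(w)-\mathbf E\psi|\le\sqrt\delta\,t$ form a large set. By Fact 2,
$$\mathbf E\,\psi(\Phi(u))=\mathbf E\,\psi(u)\pm o(t).\tag{4}$$

Let $W_a^0$ and $W_a^{\ge2}$ be the Fourier weights of $(-1)^{\Phi_a}$ on level 0 and on levels at least 2. Apply (4) to the distance from the coordinatewise majority value of $\Phi$. This gives $\sum_aW_a^0=o(t)$.

Next, obtain $\tilde u$ by flipping each bit of $u$ independently with probability $1/4$. By Fact 1,
$$t/2-o(t)\le\sum_a\mathbf E(-1)^{\Phi_a(u)+\Phi_a(\tilde u)}\le\sum_a\Big(\tfrac12+\tfrac12W_a^0-\tfrac14W_a^{\ge2}\Big),$$
so $\sum_aW_a^{\ge2}=o(t)$.

The theorem of Friedgut, Kalai and Naor [FKN02] states that a Boolean function with Fourier weight $\gamma$ outside level 1 is $O(\gamma)$-close to a coordinate or its negation. Hence there are $\phi:[t]\to[t]$ and $b$ with $\mathbf E\operatorname{dist}(\Phi(u),(u\circ\phi)\oplus b)=o(t)$.

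Take a maximal family of disjoint pairs $\{a,a'\}$ with $\phi(a)=\phi(a')$. Apply (4) to the number of these pairs with $w_a\oplus w_{a'}\ne b_a\oplus b_{a'}$. It shows that there are only $o(t)$ pairs. So we can make $\phi$ a permutation by changing $o(t)$ values.

If the pairs with $\operatorname{dist}(w,(w'\circ\phi)\oplus b)>\eta't$ formed a large set, Fact 2 would now give $\eta't\le o(t)$. This fails for small $\delta$. ∎

**Proof of Lemma 7.4.** Choose $E$ uniformly at random, and fix $J,\psi,b$. By Hoeffding's inequality, a given element satisfies the closeness condition in (1) with probability at most $e^{-\kappa D/8}$. The same bound holds for a given pair $\mu\ne\mu'$ in (2). These events are independent for distinct elements and for disjoint pairs.

So the probability of finding $D$ close elements, or $D$ disjoint close pairs, is at most $2(|\mathcal M|^2e^{-\kappa D/8})^D\le2e^{-\kappa D^2/10}$. There are only $(2D+1)^D$ triples $(J,\psi,b)$, so some $E$ avoids all these events. This proves (1).

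For (2), a maximal family of disjoint close pairs covers fewer than $2D$ elements. Every other counted element $\mu$ has its partner $\mu'$ among them. By (1), each such partner accounts for fewer than $D$ elements. The total is at most $2D+2D^2\le4D^2$. ∎
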